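\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem*{question}{Question}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sh}{\mathbb S}
\newcommand{\ut}{\widetilde u}
\newcommand{\Gt}{\widetilde G}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hamiltonian circle actions with minimal even Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact symplectic manifold of dimension $2n$ whose even Betti numbers all equal $1$, and write $c_1(M)=kx$, where $x$ is the primitive symplectic class. Suppose $M$ carries a nontrivial Hamiltonian circle action, with arbitrary fixed point set. We first prove that the small quantum cohomology of $M$ is semisimple, that the odd Betti numbers of $M$ vanish, and that $k$ divides $n$ or $n+1$. We then show that if $k>\frac{n+1}{2}$, the integral cohomology ring modulo torsion, the total Chern class and the weights are those of a standard circle action on $\CP^n$, or on $\Gt_2(\R^{n+2})$ with $n\geq 3$ odd. The bound $\frac{n+1}{2}$ is sharp.
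\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a compact connected symplectic manifold of dimension $2n>0$ with a nontrivial Hamiltonian circle action. We call it a Hamiltonian $S^1$-manifold. The powers of $[\omega]$ show that $b_{2i}(M)\geq 1$ for $0\leq i\leq n$. We say that $M$ has {\bf minimal even Betti numbers} if all these numbers equal $1$. If the fixed points are isolated, this means that there are exactly $n+1$ of them. The basic examples are $\CP^n$ and the odd-dimensional quadric $\Gt_2(\R^{n+2})$, see Examples~\ref{cpn} and \ref{quadric}.

For such an $M$ we always rescale $\omega$ so that $x=[\omega]$ generates $H^2(M;\Z)$ modulo torsion. We define the integer $k$ by
$$c_1(M)=kx\in H^2(M;\Q).$$

H.~Li \cite{L} studies the case of $n+1$ isolated fixed points. She shows that each of the conditions $k=n+1$ and $k=n$ is equivalent to a condition on one particular weight. From that weight she recovers the cohomology ring, the total Chern class and all the weights, which are those of $\CP^n$ and of $\Gt_2(\R^{n+2})$ respectively. Starting from $k=n+1$ or $k=n$, these conclusions can also be derived from the work of Hattori \cite{H}.

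In this paper we drop the assumption that the fixed points are isolated, and we treat the whole range $k>\frac{n+1}{2}$. Our first theorem holds with no assumption on $k$.

\begin{theorem}\label{main1}
Let $(M,\omega)$ be a compact $2n$-dimensional Hamiltonian $S^1$-manifold with minimal even Betti numbers, and let $c_1(M)=kx$. Then $k>0$, and all the following hold.
\begin{enumerate}
\item Small quantum multiplication by $c_1(M)$, with quantum parameter $1$, has $n+1$ distinct eigenvalues on $H^{\ev}(M;\C)$.
\item $H^j(M;\Q)=0$ for all odd $j$. Hence $H^*(M;\Q)\cong H^*(\CP^n;\Q)$, and the small quantum cohomology of $M$ is semisimple.
\item $k$ divides $n$ or $n+1$.
\end{enumerate}
\end{theorem}

In particular, $k$ never lies strictly between $\frac{n+1}{2}$ and $n$. The next theorem follows from this and from Propositions~\ref{ring}, \ref{weights} and \ref{chern}.

\begin{theorem}\label{main2}
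Let $(M,\omega)$ be a compact $2n$-dimensional Hamiltonian $S^1$-manifold with minimal even Betti numbers, and let $c_1(M)=kx$. Assume $k>\frac{n+1}{2}$. Then either $k=n+1$, or $k=n$ and $n\geq 3$ is odd. Let $X=\CP^n$ in the first case and $X=\Gt_2(\R^{n+2})$ in the second. Then all the following hold.
\begin{enumerate}
\item The ring $H^*(M;\Z)/\mathrm{torsion}$ is isomorphic to $H^*(X;\Z)$.
\item This isomorphism takes $c(M)$ to $c(X)$.
\item The dimensions of the fixed components of $M$, and the weights along them, are those of a standard circle action on $X$.
\end{enumerate}
\end{theorem}

If the fixed points are isolated, then $H^*(M;\Z)$ has no torsion by Morse theory. So Theorem~\ref{main2} contains the ring, Chern class and weight statements of \cite{L}. The inequality cannot be weakened: the Fano threefold $V_5$ and a $10$-dimensional coadjoint orbit of $G_2$ have $k=\frac{n+1}{2}$ (Example~\ref{others}). If $\omega$ is K\"ahler, then Theorem~\ref{main2} and the theorem of Kobayashi and Ochiai \cite{KO} show that $M$ is biholomorphic to $X$.

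Both theorems bear on the following question of Tolman \cite{T}.

\begin{question}
Let $M$ be a compact Hamiltonian $S^1$-manifold with minimal even Betti numbers. Does $M$ have the integral cohomology groups of $\CP^n$? Does the ring $H^*(M;\Z)$ determine $c(M)$?
\end{question}

Theorem~\ref{main1} answers the first part affirmatively modulo torsion, in every dimension and for every fixed point set. Theorem~\ref{main2} answers the second part, modulo torsion, among manifolds with $k>\frac{n+1}{2}$. We do not exclude torsion when the fixed points are not isolated, and we do not classify the manifolds with $k\leq\frac{n+1}{2}$. In particular we do not prove the conjecture stated in \cite{L}, a symplectic form of Petrie's conjecture \cite{P}. It asserts that $c(M)=(1+x)^{n+1}$ when the fixed points are isolated and $M$ has the integral cohomology ring of $\CP^n$. Our theorems show that in a counterexample, $k$ would be a divisor of $n$ or $n+1$ not exceeding $\frac{n+1}{2}$.

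Earlier answers to the question restrict either the dimension or the fixed point set. Tolman \cite{T} settles dimension $6$. Godinho and Sabatini \cite{GS} and Jang and Tolman \cite{JT} settle dimension $8$ with isolated fixed points. Li and Tolman \cite{LT} treat two fixed components. For $n+1$ isolated fixed points, it was known that $k\leq n+1$ \cite{H} and that $k$ divides $c_1c_{n-1}[M]=\frac12 n(n+1)^2$ \cite{GS}; see also \cite{Sa}. For $n=11$, say, these conditions allow $k=8$ and $k=9$, which Theorem~\ref{main1} excludes. Recently Holmes \cite{Ho} used Gromov--Witten theory to classify the graphs of Hamiltonian GKM spaces of pseudoindex at least $n$.

Theorem~\ref{main1} also applies to complete intersections.

\begin{maincor}\label{ci}
Let $M$ be a smooth complete intersection of odd complex dimension $n\geq 3$, other than $\CP^n$ and the quadric. Then no symplectic form on $M$ is invariant under a nontrivial circle action.
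\end{maincor}

This was known for $n=3$, even for smooth actions, by Dessai and Wiemeler \cite{DW}. In higher dimensions it was known under restrictions on the fixed point set, by Lindsay \cite{Lin}.

Our main tool is the shift operator of the circle action. It is an equivariant version of Seidel's automorphism \cite{Se}, developed in \cite{OP, I} and constructed for monotone symplectic manifolds in \cite{LJ, GMP}. Equivariant quantum cohomology gives a plane curve of degree $n+1$, and the shift operator gives a differential equation for its branches. This equation is a form of the known Lagrangian property of the spectrum \cite[Corollary 1.4]{GMP}. Our contribution is to use it to show that the branches cannot meet in the nonequivariant limit. The passage from semisimplicity to the vanishing of odd cohomology is due to Hertling, Manin and Teleman \cite{HMT}. For Theorem~\ref{main2} we adapt the $K$-theoretic methods of Petrie \cite{P} and Hattori \cite{H}, allowing fixed components of positive dimension.

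Section~\ref{prelim} recalls equivariant quantum cohomology and the shift operator. Section~\ref{basic} gives examples and describes the quantum cohomology ring. Section~\ref{c1} proves Theorem~\ref{main1} and Corollary~\ref{ci}. Section~\ref{secring} determines the cohomology ring when $k$ is $n$ or $n+1$, and Section~\ref{secweights} determines the weights and the total Chern class.

\section{Preliminaries}\label{prelim}

From now on, $(M,\omega)$ is a compact $2n$-dimensional Hamiltonian $S^1$-manifold with minimal even Betti numbers and moment map $\phi$. The action is nontrivial but need not be effective. Coefficients are rational unless stated otherwise.

Write $H^*_{S^1}(\mathrm{pt})=\Q[t]$. By \cite{K}, $\phi$ is a perfect Morse--Bott function, $H^*_{S^1}(M)$ is a free $\Q[t]$-module, and $H^*_{S^1}(M)/(t)=H^*(M)$. Restriction to the fixed point set becomes an isomorphism after inverting $t$. The class $\ut=[\omega-\phi t]$ extends $x$, and $\ut|_F=x-\phi(F)t$ on each fixed component $F$. Let $\Gamma_F$ be the sum of the weights along $F$.

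\begin{lemma}\label{normal}
We have $k>0$. After adding a constant to $\phi$, we have $c_1^{S^1}(M)=k\ut$ and $\Gamma_F=-k\phi(F)$ for all $F$.
\end{lemma}

\begin{proof}
We have $c_1^{S^1}(M)=k\ut+at$ for some constant $a$, so $\Gamma_F=-k\phi(F)+a$. Since $\Gamma_F$ is positive at the minimum of $\phi$ and negative at the maximum, $k>0$. Now replace $\phi$ by $\phi-a/k$.
\end{proof}

We keep this normalization. The lemma shows that $M$ is monotone, so the equivariant small quantum product $*$ is defined on $H^*_{S^1}(M;\C)[q]$. Here $q$ has degree $2$, and spheres in a class $\beta$ are counted with weight $q^{c_1(\beta)}$. Thus only powers of $q^k$ occur. The product is graded, associative and graded commutative. Modulo $q$ it is the cup product, and modulo $t$ it is the ordinary small quantum product.

Let $z$ be another variable of degree $2$, and put $\theta=q\,\partial/\partial q$. The {\bf quantum connection} on $H^*_{S^1}(M;\C)[z,q^{\pm1}]$ is
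$$\nabla=z\theta+c_1^{S^1}(M)*.$$
We use the following result of Liebenschutz-Jones \cite{LJ}, in the form given by Gonz\'alez, Mak and Pomerleano.

\begin{proposition}[{\cite[Theorems 1.1 and 1.2]{GMP}}]\label{shift}
For a Hamiltonian circle action on a closed monotone symplectic manifold $M$, there is a $\C[z,q^{\pm1}]$-linear, degree preserving bijection $\Sh$ of $H^*_{S^1}(M;\C)[z,q^{\pm1}]$ such that
$$\Sh(t\alpha)=(t+z)\Sh(\alpha)\quad\text{for all }\alpha,\qquad\text{and}\qquad \Sh\nabla=\nabla\Sh.$$
\end{proposition}

Other sign conventions amount to replacing $z$ by $-z$ or $\Sh$ by $\Sh^{-1}$.

Fix a homogeneous $\C[t]$-basis of $H^{\ev}_{S^1}(M;\C)$. Let $Y(t,q)$ be the matrix of $c_1^{S^1}(M)*$ in this basis. On coordinate vectors, $\Sh$ acts by $v(t)\mapsto Bv(t+z)$, where $B\in GL_{n+1}(\C[t,z,q^{\pm1}])$. The relation $\Sh\nabla=\nabla\Sh$ becomes
\begin{equation}\label{inter}
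z\,\theta B+Y(t,q)\,B=B\,Y(t+z,q).
\end{equation}

\section{Examples and basic results}\label{basic}

The standard actions of Theorem~\ref{main2} are those in the next two examples. In both, $\phi_0<\dots<\phi_r$ are real numbers and $d_0,\dots,d_r\geq0$ are integers with $\sum(d_j+1)=n+1$.

\begin{example}\label{cpn}
Suppose that all $\phi_j-\phi_0$ are integers. Let the circle act on $\C^{n+1}$ with weights $\phi_j-\phi_0$ of multiplicity $d_j+1$. The induced action on $\CP^n$ has fixed components $F_i=\CP^{d_i}$. The weights along $F_i$ are $\phi_j-\phi_i$ with multiplicity $d_j+1$, for $j\neq i$. The cohomology ring is $\Z[x]/(x^{n+1})$, and $c(\CP^n)=(1+x)^{n+1}$.
\end{example}

\begin{example}\label{quadric}
Let $n\geq3$ be odd. Suppose that the $\phi_j$ are integers, $\phi_{r-j}=-\phi_j$ and $d_{r-j}=d_j$. Let the circle act on $\C^{n+2}$ with weights $\phi_j$ of multiplicity $d_j+1$ and one additional weight $0$. It preserves a smooth quadric in $\CP^{n+1}$, which is $\Gt_2(\R^{n+2})$. The fixed component $F_i$ is $\CP^{d_i}$ if $\phi_i\neq0$, and a quadric of complex dimension $d_i$ if $\phi_i=0$. The weights along $F_i$ are as in Example~\ref{cpn}, except that when $\phi_i\neq0$, one weight $-2\phi_i$ is replaced by $-\phi_i$. The cohomology ring is $\Z[x,x']/(x^{\frac{n+1}{2}}-2x',x'^2)$, and the total Chern class is $(1+x)^{n+2}/(1+2x)$.
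\end{example}

\begin{example}\label{others}
The Fano threefold $V_5$ has a Hamiltonian circle action with four fixed points \cite{M}; it has $k=2$ and $\int x^3=5$. The adjoint variety of $G_2$ has one with six fixed points; it has $n=5$, $k=3$ and $\int x^5=18$. So Theorem~\ref{main2} fails for $k=\frac{n+1}{2}$.

Both hypotheses are needed in Theorem~\ref{main1}(3). The cubic fivefold has minimal even Betti numbers and $(n,k)=(5,4)$. The Grassmannian of $2$-planes in $\C^5$ has Hamiltonian circle actions and $(n,k)=(6,5)$.
\end{example}

\begin{lemma}[{\cite[Section 3]{T}}]\label{order}
The fixed components of $M$ can be labelled $F_0,\dots,F_r$ so that, with $\dim F_i=2d_i$ and $\phi_i=\phi(F_i)$, we have $\phi_0<\dots<\phi_r$ and the Morse index of $F_i$ is $2\sum_{j<i}(d_j+1)$. Moreover $H^{\ev}(F_i)=\Q[x]/(x^{d_i+1})$ and $\sum_i(d_i+1)=n+1$.
\end{lemma}

We write $\Gamma_i=\Gamma_{F_i}=-k\phi_i$. These integers are distinct, $r\geq1$, and $\phi_0<0<\phi_r$.

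\begin{lemma}\label{present}
Let $f(y,t,q)=\det(y-Y(t,q))$. It is homogeneous of degree $n+1$, monic in $y$, and involves only powers of $q^k$.
\begin{enumerate}
\item Sending $y$ to $c_1^{S^1}(M)$ identifies $\C[y,t,q]/(f)$ with the even part of the equivariant quantum cohomology ring.
\item $f(y,t,0)=\prod_i(y-\Gamma_it)^{d_i+1}$.
\item There is $s\in\C[y,t,q^{\pm1}]$, homogeneous of degree $0$ and invertible modulo $f$, such that $B|_{z=0}=s(Y,t,q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $(t,q)$, the quantum powers of $c_1^{S^1}(M)$ with exponents $0,\dots,n$ reduce to the basis $1,kx,\dots,(kx)^n$ of $H^{\ev}(M;\C)$. By the graded Nakayama lemma they form a basis over $\C[t,q]$, which gives (1). Part (2) follows by inverting $t$ and restricting to the fixed components.

By (\ref{inter}), $B|_{z=0}$ commutes with $Y$. By (1), it is therefore multiplication by an element of $\C[y,t,q^{\pm1}]/(f)$. This element is a unit of degree $0$, because $\Sh$ is bijective and preserves degree.
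\end{proof}

\section{On $c_1(M)$ and the proof of Theorem~\ref{main1}}\label{c1}

We regard the roots $y_a$ of $f$ as algebraic functions of $(t,q)$, homogeneous of degree $1$. We do not yet know that they are simple. Put $S_a=s(y_a,t,q)$. The symbols $s_y$ and $s_t$ denote partial derivatives of $s$.

\begin{lemma}\label{ode}
Each root satisfies $\partial_ty_a=\theta\log S_a$. Consequently
\begin{equation}\label{odet}
(s+ts_y)\,\partial_ty_a=-ts_t\qquad\text{at }(y_a,t,q),
\end{equation}
and
\begin{equation}\label{odeq}
y_a-\theta y_a=\theta\log S_a\qquad\text{at }t=1.
\end{equation}
\end{lemma}

\begin{proof}
Write $B=B_0+zB_1+\cdots$. The coefficient of $z$ in (\ref{inter}) gives
$$\partial_tY=B_0^{-1}\theta B_0+[Y,B_0^{-1}B_1].$$
Near a generic point $(t,q)$, choose a holomorphic frame adapted to the generalized eigenspaces of $Y$. In this frame $Y$ and $B_0$ are block diagonal. The change of frame adds to the equation only terms of the form $[Y,C]$ and $C-B_0^{-1}CB_0$. The diagonal blocks of such terms have trace zero. On the block of $y_a$, of size $m$ say, the only eigenvalue of $B_0$ is $S_a$. Taking traces on this block gives $m\,\partial_ty_a=m\,\theta\log S_a$.

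Since $S_a$ has degree $0$, we have $\theta\log S_a=-t\,\partial_t\log S_a$, and the chain rule gives (\ref{odet}). Since $y_a$ has degree $1$, we have $t\,\partial_ty_a=y_a-\theta y_a$, which gives (\ref{odeq}).
\end{proof}

\begin{lemma}\label{unique}
Set $q=1$. Let $(y_0,t_0)$ be a zero of $f$ at which $s+ts_y\neq0$. Then all the roots of $f$ which tend to $y_0$ as $t\to t_0$ coincide, and this root is holomorphic at $t_0$. This applies to every zero with $t_0=0$, and in that case the root has derivative $0$ at $t=0$.
\end{lemma}

\begin{proof}
Along a short segment issuing from $t_0$, each such root is continuous. By (\ref{odet}) it solves the equation $y'=-ts_t/(s+ts_y)$, whose right side is holomorphic near $(y_0,t_0)$. So it equals the unique solution with $y(t_0)=y_0$. When $t_0=0$ the hypothesis holds, because $s$ is invertible modulo $f$.
\end{proof}

If the fixed points are isolated, then $f(y,1,0)$ has simple roots, and Lemma~\ref{unique} already proves Theorem~\ref{main1}(1). In general we must show that $f$ has no repeated factor. For this we study $s$ near $q=0$.

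By Hensel's lemma, $f(y,1,q)=\prod_if_i$ with $f_i\in\C[[q]][y]$ monic and $f_i\equiv(y-\Gamma_i)^{d_i+1}$ modulo $q$.

\begin{lemma}\label{local}
For each $i$ there is $h_i\in\C[[q]][y]$ with $h_i(\Gamma_i,0)\neq0$ such that
$$s(y,1,q)\equiv q^{\Gamma_i}h_i(y,q)\pmod{f_i}\qquad\text{in }\C((q))[y].$$
\end{lemma}

\begin{proof}
Let $R=\C[t^{\pm1}][[z]]$. It is a domain, and $t\mapsto t+z$ is an automorphism of it. After a change of basis over $\C[t^{\pm1}]$, the matrix $Y(t,0)$ is block diagonal, and its $i$-th block is $\Gamma_it$ plus a nilpotent matrix.

There are a matrix $G=1+\sum_{m\geq1}G_mq^m$ and a block diagonal matrix $Y'=Y(t,0)+O(q)$, both over $R[[q]]$, such that $z\theta G+YG=GY'$. We find them order by order, taking $G_m$ with zero diagonal blocks. Indeed, on the $(i,j)$ block with $i\neq j$, the operator $mz+[Y(t,0),\,\cdot\,]$ is $mz+(\Gamma_i-\Gamma_j)t$ plus a nilpotent operator, so it is invertible over $R$.

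The matrix $B'=G(t)^{-1}B\,G(t+z)$ is invertible over $R((q))$, and it satisfies (\ref{inter}) with $Y'$ in place of $Y$. Suppose that its $(i,j)$ block is nonzero, with lowest term $Cq^m$. Then $C$ is annihilated by an operator of the form
$$mz+\Gamma_it-\Gamma_j(t+z)+(\text{nilpotent}).$$
As $R$ is a domain, the scalar part vanishes. So $i=j$ and $m=\Gamma_i$. Thus $B'$ is block diagonal, and its $i$-th block starts with $q^{\Gamma_i}$. The same argument shows that the $i$-th block of $B'^{-1}$ starts with $q^{-\Gamma_i}$. Hence $q^{-\Gamma_i}$ times the $i$-th block of $B'$ is invertible over $R[[q]]$.

Now put $z=0$ and $t=1$. Then $G$ splits $\C[[q]][y]/(f)$ into summands invariant under $y$. Their eigenvalues modulo $q$ show that they are the rings $\C[[q]][y]/(f_i)$. We have shown that multiplication by $q^{-\Gamma_i}s$ is an automorphism of the $i$-th one. So $q^{-\Gamma_i}s$ is a unit of that ring.
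\end{proof}

\begin{proposition}\label{reduced}
The polynomial $f$ has no repeated factor.
\end{proposition}

\begin{proof}
Suppose $g$ is irreducible and $g^2$ divides $f$. Let $C\subset\CP^2$ be the curve $g=0$. Since $g$ is monic in $y$, the coordinates $t$ and $q$ have no common zero on $C$. The branches of $C$ at $q=0$ are given by Puiseux series $y_a(1,q)$, and each of them is a multiple root of some $f_i$.

\smallskip
\noindent{\bf Step 1: $s_y=0$ on $C$.}
The function $ts_y/s$ has degree $0$, so it is a rational function on $C$. It is regular where $q\neq0$. Consider a branch at $q=0$ which is a root of $f_i$. Both $f_i$ and $\partial_yf_i$ vanish on it. So Lemma~\ref{local} gives
\begin{equation}\label{sy}
s_y/s=(\partial_yh_i)/h_i\qquad\text{on this branch, at }t=1,
\end{equation}
and the right side is bounded. Hence $ts_y/s$ has no pole on the normalization of $C$, and is constant. It vanishes at the points of $C$ with $t=0$, so it is zero.

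\smallskip
\noindent{\bf Step 2: $g=y-\xi q$ for some $\xi\in\C$.}
By Step 1 and (\ref{odet}), $\partial_ty_a=-ts_t/s$ on $C$. This function also has degree $0$, is regular where $q\neq0$, and vanishes where $t=0$. At $t=1$ it equals $y_a-\theta y_a$, which is bounded as $q\to0$. So it is zero. Thus $y_a$ does not depend on $t$, and $y_a=\xi q$ by homogeneity.

In particular, there is an index $c$ with $\Gamma_c=0$, and $\xi q$ is a root of $f_c$. By Step 1 and (\ref{sy}),
\begin{equation}\label{hy}
\partial_yh_c(0,0)=0.
\end{equation}

\smallskip
\noindent{\bf Step 3: the other roots meet $\xi q$ only at $q=0$.}
Write $f=(y-\xi q)^m\hat f$, where $y-\xi q$ does not divide $\hat f$. By Step 1, $s+ts_y=s\neq0$ at every point $(\xi,t_0,1)$. By Lemma~\ref{unique}, no root other than $\xi$ tends to $\xi$ as $t\to t_0$. So $\hat f(\xi,t,1)$ has no zeros, and it is a nonzero constant $\kappa$. By homogeneity, at $t=1$ we have
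\begin{equation}\label{bezout}
\prod_b(\xi q-y_b)=\kappa\,q^{\,n+1-m},
\end{equation}
where $y_b$ runs over the $n+1-m$ roots of $\hat f$, with multiplicity.

\smallskip
\noindent{\bf Step 4: the order of contact.}
Let $\delta=y_b-\xi q$, and let $\nu$ be its order in $q$. If $y_b$ is a root of $f_i$ with $i\neq c$, then $\nu=0$. If $y_b$ is a root of $f_c$, then $\nu>0$. In that case, subtract the equations (\ref{odeq}) for $y_b$ and for $\xi q$, and use Lemma~\ref{local}:
$$\delta=\theta\big(\delta+\log h_c(y_b,q)-\log h_c(\xi q,q)\big).$$
By (\ref{hy}), the difference of the logarithms has order greater than $\nu$. Comparing leading terms gives $\nu=1$.

So each factor on the left of (\ref{bezout}) has order $0$ or $1$, and (\ref{bezout}) forces all of them to have order $1$. Hence every root of $f(y,1,q)$ is a root of $f_c$. This is impossible, since there are at least two fixed components.
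\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By Lemma~\ref{normal}, $k>0$. By Proposition~\ref{reduced}, $f(y,t,1)$ has $n+1$ distinct roots for generic $t$. By Lemma~\ref{unique}, they remain distinct at $t=0$. This proves (1). It also shows that the even part $\C[y]/(f(y,0,1))$ of the small quantum cohomology has no nonzero nilpotent elements.

For (2) we argue as in \cite{HMT}. Let $\alpha\neq0$ be a class of odd degree, and choose an odd class $\beta$ with $\int_M\alpha\beta\neq0$. Since $\int_M\alpha*\beta=\int_M\alpha\beta$, the even class $\alpha*\beta$ is nonzero. But its quantum square vanishes by graded commutativity, a contradiction.

For (3), let $e$ be the remainder of $n+1$ on division by $k$. Since $f(y,0,q)$ is homogeneous of degree $n+1$ and involves only powers of $q^k$, it is divisible by $y^e$. By (1), $e\leq1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ci}]
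By the Lefschetz hyperplane theorem, $M$ is simply connected and has minimal even Betti numbers. So a symplectic circle action is Hamiltonian, and Theorem~\ref{main1} gives $b_n(M)=0$. The only odd-dimensional complete intersections with $b_n=0$ are projective spaces and quadrics, see \cite{EM}.
\end{proof}

We will need one more consequence of Lemma~\ref{unique}.

\begin{lemma}\label{mean}
We have $\sum_i(d_i+1)\phi_i=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{present}, the sum of the roots of $f$ is $\sum_i(d_i+1)\Gamma_it$ plus a constant multiple of $q$. By Lemma~\ref{unique}, its derivative in $t$ vanishes at $t=0$.
\end{proof}

\section{From $c_1(M)$ to the ring $H^*(M;\Z)$}\label{secring}

In the last two sections we assume $k>\frac{n+1}{2}$. By Theorem~\ref{main1},
$$k=n+1-\eps,\qquad\text{where }\eps\in\{0,1\}.$$

Composing the action with $\lambda\mapsto\lambda^k$ multiplies $\phi$ and all the weights by $k$. So in proving formulas for the weights and Chern classes, we may assume that the $\phi_i$ are integers. Then $\ut=c_1^{S^1}(L)$ for an equivariant line bundle $L$. Let $\zeta=e^t$ be the standard character of $S^1$. Then $\ch L|_{F_i}=e^x\zeta^{-\phi_i}$.

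Let $r_\alpha+w_\alpha t$ be the equivariant Chern roots of the normal bundle $N_i$ of $F_i$. In $H^{\ev}(F_i)[\zeta^{\pm1}]$, put
\begin{align*}
\Lambda_i^-&=\prod_{w_\alpha<0}(1-e^{-r_\alpha}\zeta^{-w_\alpha}),&
\Pi_i^-&=\prod_{j<i}(1-e^{-x}\zeta^{\phi_i-\phi_j})^{d_j+1},\\
\Lambda_i^+&=\prod_{w_\alpha>0}(1-e^{-r_\alpha}\zeta^{-w_\alpha}),&
\Pi_i^+&=\prod_{j>i}(1-e^{-x}\zeta^{\phi_i-\phi_j})^{d_j+1}.
\end{align*}
The elements $\Lambda_i^-$ and $\Pi_i^-$ are polynomials in $\zeta$, and $\Lambda_i^+$ and $\Pi_i^+$ are polynomials in $\zeta^{-1}$. All four have constant term $1$ and invertible leading coefficient. Let $W_i^\pm$ be the degree of $\Lambda_i^\pm$, so that $W_i^+-W_i^-=\Gamma_i$. Finally, put
$$T=\int_M\Td(M),\qquad \delta=\int_Mx^n,\qquad \delta_i=\int_{F_i}x^{d_i}.$$

\begin{lemma}\label{index}
We have $\delta=2^\eps T$. For each $i$,
$$\delta_i\Td(F_i)\,\Pi_i^-\Pi_i^+
=T\Big(\frac{x}{1-e^{-x}}\Big)^{d_i+1}(1+e^{-x}\zeta^{\phi_i})^\eps\,\Lambda_i^-\Lambda_i^+.$$
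\end{lemma}

\begin{proof}
Put $\Theta_i=\Td(F_i)/(\Lambda_i^-\Lambda_i^+)$. By the fixed point formula \cite{AS}, the equivariant index of the $\mathrm{Spin}^c$ Dirac operator twisted by $L^m$ is
$$\chi(m)=\sum_i\int_{F_i}e^{mx}\zeta^{-m\phi_i}\,\Theta_i.$$
This is a Laurent polynomial in $\zeta$. Let $\sigma=-m/k$. The $i$-th term is
$$O\big(\zeta^{-\sigma W_i^+-(1-\sigma)W_i^-}\big)\ \text{ as }\zeta\to\infty,\qquad
O\big(\zeta^{(1-\sigma)W_i^++\sigma W_i^-}\big)\ \text{ as }\zeta\to0.$$
Hence $\chi(m)=0$ for $-k<m<0$, and $\chi(0)$ and $\chi(-k)$ are constants. Evaluating at $\zeta=1$ gives $\chi(0)=T$ and $\chi(-k)=\int_Me^{-c_1}\Td(M)=(-1)^nT$.

Consider the rational function of $v$
$$\mathcal G(v)=\sum_i\int_{F_i}\frac{\Theta_i}{1-ve^x\zeta^{-\phi_i}}
=\frac{\mathcal N(v)}{\prod_j(1-v\zeta^{-\phi_j})^{d_j+1}},$$
where $\mathcal N$ is a polynomial in $v$. Its expansion at $v=0$ is $\sum_{m\geq0}\chi(m)v^m$. Its expansion at $v=\infty$ is $-\sum_{m\geq1}\chi(-m)v^{-m}$. By Lemma~\ref{mean}, the leading term of the denominator is $(-v)^{n+1}$. So $\mathcal N(0)=T$, $\deg\mathcal N\leq\eps$, and the coefficient of $v^\eps$ in $\mathcal N$ is $T$. Thus
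$$\mathcal N(v)=T(1+v)^\eps.$$
At $\zeta=1$ we have $\chi(m)\sim\delta m^n/n!$, which gives $\delta=2^\eps T$.

Now substitute $v=\zeta^{\phi_i}e^{-\eta}$. Only the $i$-th term of $\mathcal G$ has a pole at $\eta=0$. The function $1/(1-e^{x-\eta})$ differs from $1/(\eta-x)=\sum_lx^l\eta^{-l-1}$ by a function regular at $\eta=0$. View $\Theta_i$ as a polynomial in $x$ of degree at most $d_i$, with coefficients in $\Q(\zeta)$. Then the polar part of $\mathcal G$ at $\eta=0$ is $\delta_i\eta^{-d_i-1}\Theta_i(\eta)$. Multiply both expressions for $\mathcal G$ by $\eta^{d_i+1}$, reduce modulo $\eta^{d_i+1}$, and rename $\eta$ as $x$. This gives the claimed identity.
\end{proof}

The next lemma separates the negative weights from the positive ones.

\begin{lemma}\label{divide}
We have $\Pi_i^\pm=\Lambda_i^\pm\Psi_i^\pm$ for some $\Psi_i^\pm\in H^{\ev}(F_i)[\zeta^{\pm1}]$.
\end{lemma}

\begin{proof}
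We use equivariant $K$-theory tensored with $\Q$. Let $M_j^-$ and $M_j^+$ be sublevel sets of $\phi$ at levels just below and just above $\phi_j$. By Morse theory and the Thom isomorphism, $K^*_{S^1}(M_j^+,M_j^-)\cong K^*(F_j)[\zeta^{\pm1}]$. This module is annihilated by
$$\gamma_j=(1-L^{-1}\zeta^{-\phi_j})^{d_j+1},$$
because $\ch\gamma_j|_{F_j}=(1-e^{-x})^{d_j+1}=0$. By the exact sequences of these pairs and induction, $\prod_{j<i}\gamma_j$ annihilates $K^*_{S^1}(M_i^-)$. So it restricts to zero on $M_i^-$, and its restriction to $M_i^+$ comes from $K^0_{S^1}(M_i^+,M_i^-)$. Its restriction $\Pi_i^-$ to $F_i$ is therefore a multiple of the Euler class $\Lambda_i^-$ of the negative normal bundle. For $\Pi_i^+$, use $-\phi$.
\end{proof}

\begin{lemma}\label{psi}
If $\eps\phi_i=0$, then $\Psi_i^-=\Psi_i^+=1$. Otherwise one of them is $1$ and the other is $1+e^{-x}\zeta^{\phi_i}$; the latter is $\Psi_i^-$ if $\phi_i>0$ and $\Psi_i^+$ if $\phi_i<0$. Moreover $\delta_0=\delta_r=T$.
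\end{lemma}

\begin{proof}
The element $\Psi_i^-$ is a polynomial in $\zeta$, and $\Psi_i^+$ is a polynomial in $\zeta^{-1}$. Both have constant term $1$ and invertible leading coefficient. Let $b^-$ and $b^+$ be their degrees. By Lemmas~\ref{normal} and \ref{mean},
$$b^--b^+=\sum_j(d_j+1)(\phi_i-\phi_j)+\Gamma_i=(n+1-k)\phi_i=\eps\phi_i.$$
By Lemma~\ref{index},
\begin{equation}\label{psieq}
\delta_i\Td(F_i)\,\Psi_i^-\Psi_i^+=T\Big(\frac{x}{1-e^{-x}}\Big)^{d_i+1}(1+e^{-x}\zeta^{\phi_i})^\eps.
\end{equation}
Comparing the spread of the exponents of $\zeta$ on both sides gives $b^-+b^+=\eps|\phi_i|$. So $b^+=0$ if $\eps\phi_i\geq0$, and $b^-=0$ if $\eps\phi_i\leq0$. The remaining factor is read off from (\ref{psieq}). If $\phi_i\neq0$, the coefficient of $x^0\zeta^0$ in (\ref{psieq}) gives $\delta_i=T$. This applies to $i=0$ and $i=r$.
\end{proof}

\begin{proposition}\label{ring}
If $k=n+1$, then $H^*(M;\Z)/\mathrm{torsion}=\Z[x]/(x^{n+1})$. If $k=n$, then $n\geq3$ is odd and
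$$H^*(M;\Z)/\mathrm{torsion}=\Z[x,x']/(x^{\frac{n+1}{2}}-2x',\,x'^2).$$
\end{proposition}

\begin{proof}
By Theorem~\ref{main1}, the odd cohomology is torsion. Let $e_j$ be the positive integer such that $x^j/e_j$ generates $H^{2j}(M;\Z)$ modulo torsion. Then $e_0=e_1=1$, and $e_je_l$ divides $e_{j+l}$ whenever $j+l\leq n$. By Poincar\'e duality, $e_je_{n-j}=\delta$.

We claim that $T=1$. Reversing the action if necessary, assume $d=d_0\leq d_r$, so that $n\geq2d+1$. All components other than $F_0$ have Morse index at least $2d+2$. Hence $H^j(M;\Z)\to H^j(F_0;\Z)$ is an isomorphism for $j\leq2d$. Poincar\'e duality on $F_0$ and Lemma~\ref{psi} give
$$e_je_{d-j}=\delta_0=T\qquad\text{for }0\leq j\leq d.$$
Suppose a prime $p$ divides $T$, and let $l=\lceil d/2\rceil$. Since $e_{d-l}$ divides $e_l$, the prime $p$ divides $e_l$. Since $d+2l\leq n$, the product $e_de_l^2=Te_l^2$ divides $e_n=\delta=2^\eps T$. So $p^2$ divides $2$, which is absurd. This proves the claim, and so $\delta=2^\eps$.

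If $\eps=0$, all $e_j$ equal $1$. If $\eps=1$, then $e_je_{n-j}=2$ for all $j$. So $n$ is odd, $e_j=1$ for $j<n/2$, and $e_j=2$ for $j>n/2$. Finally $n\neq1$, because $e_1=1$.
\end{proof}

\section{From $c_1(M)$ to all the weights and to the total Chern class $c(M)$}\label{secweights}

We keep the notation of Section~\ref{secring}.

\begin{proposition}\label{weights}
Let $\eps_i=\eps$ if $\phi_i\neq0$, and $\eps_i=0$ if $\phi_i=0$. Then
\begin{equation}\label{chN}
\ch N_i=\sum_{j\neq i}(d_j+1)e^x\zeta^{\phi_j-\phi_i}+\eps_i\big(e^x\zeta^{-\phi_i}-e^{2x}\zeta^{-2\phi_i}\big).
\end{equation}
The dimensions of the $F_i$ and the weights along them are those of an action in Example~\ref{cpn} if $k=n+1$, and in Example~\ref{quadric} if $k=n$.
\end{proposition}

\begin{proof}
Let $\psi^m$ be the Adams operation, which sends $x$ to $mx$ and $\zeta$ to $\zeta^m$. Let $\mu$ be the Chern character of the dual of the negative normal bundle of $F_i$. As power series in $\zeta$,
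$$-\log\Lambda_i^-=\sum_{m\geq1}\frac{\psi^m\mu}{m}.$$
The map $\mu\mapsto\sum_m\psi^m\mu/m$ is linear. It is injective on polynomials in $\zeta$ without constant term, since it preserves the lowest term.

Now $\Lambda_i^-=\Pi_i^-/\Psi_i^-$. By Lemma~\ref{psi}, $1/\Psi_i^-$ is either $1$ or $(1-a)/(1-a^2)$ with $a=e^{-x}\zeta^{\phi_i}$. Taking logarithms gives the terms of (\ref{chN}) with negative exponent. The same argument for $\Lambda_i^+$ gives the terms with positive exponent.

Setting $x=0$ in (\ref{chN}) gives the weights in terms of $\phi$. This description is unchanged by rescaling, so it holds for the original action. If $k=n+1$, these are the weights of Example~\ref{cpn}.

Suppose $k=n$ and $\phi_i\neq0$. Then $-\phi_i$ is a weight, so $\phi_i$ is an integer. The negative term in (\ref{chN}) must be cancelled, so $\phi_j=-\phi_i$ for some $j$. The subbundle of $N_i$ of weight $-2\phi_i$ then has rank $d_j$ and total Chern class $(1+x)^{d_j+1}/(1+2x)$. The coefficient of $x^{d_j+1}$ in this series is $(1-2)^{d_j+1}\neq0$. Hence $x^{d_j+1}=0$ on $F_i$, that is, $d_i\leq d_j$. By symmetry $d_i=d_j$. So the data are those of Example~\ref{quadric}.
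\end{proof}

\begin{proposition}\label{chern}
In rational equivariant cohomology,
$$c^{S^1}(M)=\Big(\frac{1+\ut}{1+2\ut}\Big)^{\eps}\,\prod_{j=0}^r(1+\ut+\phi_jt)^{d_j+1}.$$
In particular, modulo torsion, $c(M)=(1+x)^{n+1}$ if $k=n+1$, and $c(M)=(1+x)^{n+2}/(1+2x)$ if $k=n$.
\end{proposition}

\begin{proof}
The right side is the total Chern class of the virtual bundle
$$E=\sum_j(d_j+1)L\zeta^{\phi_j}-1+\eps(L-L^2),$$
which has rank $n$. It suffices to show that, for each $m\geq1$, the part $D_m$ of $\ch(TM-E)$ of degree $2m$ vanishes.

The classes $1,\ut,\dots,\ut^n$ form a $\Q[t]$-basis of $H^*_{S^1}(M)$. So $D_m=t^m\rho(\ut/t)$ for a polynomial $\rho$ of degree at most $\min(m,n)$. By (\ref{chN}), the restriction of $\ch(TM-E)$ to $F_i$ does not involve $t$. Hence $D_m|_{F_i}$ is a rational multiple of $x^m$. Since $\ut|_{F_i}=x-\phi_it$, the polynomial $\rho$ vanishes at $-\phi_i$ to order at least $\min(m,d_i+1)$.

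If some $d_i+1\geq m$, the sum of these orders exceeds $m$, because there are at least two fixed components. Otherwise the sum is at least $n+1$. In both cases it exceeds $\min(m,n)$, so $\rho=0$.
\end{proof}

\end{document}
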